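\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\good}{\mathcal{G}}
\newcommand{\dist}{\mathit{dist}}
\newcommand{\len}{\mathit{len}}
\newcommand{\birth}{\mathit{birth}}
\newcommand{\reg}{\mathit{reg}}
\newcommand{\alt}{\mathit{alt}}
\newcommand{\Nb}{\overline{N}}

\title{Decremental $s$-$t$ Shortest Paths in DAGs\\ with Polylogarithmic Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
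We give a Las Vegas data structure that maintains a $(1+\eps)$-approximate shortest path between two given vertices of a weighted \emph{directed} acyclic graph under edge deletions, with \emph{polylogarithmic} expected amortized update time. The path is stored explicitly, and the time bound holds against an adversary that adapts to the reported distances.

Except in very dense graphs, the best earlier algorithms for this problem have an $n^{o(1)}$ overhead and rely on interior point methods and dynamic expander hierarchies. Ours is elementary: it subtracts a heavy-tailed random bonus from every edge weight and maintains the \emph{exact} shortest path of the perturbed graph.
\end{abstract}

\section{Introduction}

A partially dynamic graph receives either only edge insertions (it is \emph{incremental}) or only edge deletions (it is \emph{decremental}). Approximate distances from a source can now be maintained in almost-linear total time $m^{1+o(1)}$ in both cases, in undirected graphs~\cite{HKN18,BGS21} as well as in directed graphs~\cite{CKLMP24,BCKLMPS24,Liu26,CLMW26}.\footnote{Throughout, $n$ and $m$ are the initial numbers of vertices and edges. In the informal discussion, $\eps$ is constant, weights are polynomially bounded, and $\tilde O(\cdot)$ hides polylogarithmic factors.} These algorithms are built on hierarchies with many levels. Each level multiplies the error or the number of induced updates by some factor, and the product of these factors is the $n^{o(1)}$ overhead.

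Forster, Nazari, and Probst Gutenberg~\cite{FNP23} singled out this overhead as a bottleneck shared by partially dynamic distance algorithms. They removed it for all-pairs distances with polylogarithmic stretch in incremental undirected graphs. Two features of that setting help:
\begin{itemize}
\item A path that has been found never disappears.
\item Distances are symmetric, so a vertex can be replaced by a nearby pivot at a small cost.
\end{itemize}
Decremental directed graphs have neither feature. To our knowledge, polylogarithmic update time was not known there even for a single pair of vertices in a sparse directed acyclic graph (DAG), and even against an oblivious adversary.

\paragraph{Our Result.}
We remove the overhead for this problem, at every density and with stretch $1+\eps$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given $\eps\in(0,1]$, vertices $s\ne t$, and a DAG $G$ with real edge weights in $[1,W]$ undergoing edge deletions, explicitly maintains an estimate $\widetilde d$ and an $s$-$t$ path $P$ with
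\[
\dist_G(s,t)\le w(P)\le\widetilde d\le(1+\eps)\cdot\dist_G(s,t),
\]
and reports when $t$ becomes unreachable. It is always correct. Its expected total update time is $O(\eps^{-1}m\log^7 m\log(nW))$, also if the adversary chooses the deletions depending on the values of $\widetilde d$.
\end{theorem}

Since $P$ is explicit, the theorem also shows that a near-shortest path can be kept with polylogarithmically many expected edge changes per deletion, amortized, although the path may have $\Omega(n)$ edges. The underlying data structure accepts weights of either sign, which gives the analogous result for critical paths.

\begin{corollary}\label{cor:longest}
In the same setting and time bound, one can maintain an $s$-$t$ path whose weight is at least $1-\eps$ times the weight of a longest $s$-$t$ path.
\end{corollary}

The result has clear limits. It concerns one pair of vertices and acyclic graphs, and the time bound does not cover an adversary that sees $P$. In particular, it does not settle the question from~\cite{FNP23} of whether decremental all-pairs distances can be maintained deterministically with polylogarithmic stretch and update time.

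\paragraph{Prior Work.}
Reachability from a source can be maintained under deletions in linear total time in DAGs~\cite{Ita88} and in near-linear expected time in general digraphs~\cite{BPW19}. Distances have been much harder. Even--Shiloach trees and their weighted variants take $\tilde O(mn)$ total time~\cite{ES81,Kin99,Ber16}, and conditional lower bounds stand in the way of fast exact algorithms~\cite{RZ11,HKNS15}. Henzinger, Krinninger, and Nanongkai~\cite{HKN14,HKN15} obtained the first polynomial improvements for approximate distances in digraphs. Bernstein, Probst Gutenberg, and Wulff-Nilsen~\cite{BPW20} achieved $\tilde O(\min\{n^2,mn^{2/3}\})$ against an oblivious adversary, which is near-linear only for very dense graphs.

The state of the art uses dynamic interior point methods. Van den Brand et al.~\cite{BCKLMPS24} maintain a single-pair distance under deletions in time $m^{1+o(1)}$, and Cui, Li, Miao, and Wang~\cite{CLMW26} extended this to all distances from a source. These algorithms are deterministic and allow cycles, so they are more general than ours. They inherit their overhead from a dynamic expander hierarchy. For the incremental counterparts see~\cite{CKLMP24,Liu26,KMPS26}.

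Several ingredients of our approach have precedents. Random vertices on a path, together with the subgraphs formed by the short paths between them, were used in~\cite{HKN14,HKN15}. Our bound on the size of such subgraphs resembles the bound on bunches of Thorup and Zwick~\cite{TZ05}, and our levels are those of a skip list~\cite{Pug90}. Stabilizing an optimum by a fixed random perturbation is the idea behind following the perturbed leader~\cite{KV05}. Our analysis of the second-best solution follows the pattern of the isolation lemma~\cite{MVV87} and of the winner gap in smoothed analysis~\cite{BV06}. The new ingredient is a perturbation that acts on all scales at once, so that one monotone quantity pays for every level of the hierarchy.

\section{Overview}\label{sec:overview}

After scaling, the task is the following. The initial distance is $L$. We must keep a path of weight at most $L+2B$ until the distance exceeds $L+B$, where $B=\Theta(m\log m)$.

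\paragraph{Why random pivots are not enough.}
A natural plan is to pick a random vertex $p$ on a near-shortest path, recurse on $(s,p)$ and $(p,t)$, and resample when $p$ becomes useless. Each resampling creates new subproblems, however, and the deletions can damage those again before their own pivot is discarded. The obvious analysis then loses a constant factor on each of the $\Theta(\log n)$ levels. The trouble is that the choice of $p$ ignores how much damage the subproblems below $p$ have already taken.

\paragraph{Heavy-tailed bonuses.}
We let a single objective make all the choices. Each edge gets level $j$ with probability about $2^{-j}$, and then a random bonus in $[2^j,2^{j+1})$ is subtracted from its weight. The bonuses sum to $O(m\log m)$, so the perturbed shortest path $P$ is good enough, and we maintain it exactly. Its length never decreases and has a range of $O(m\log m)$. Hence, if we delete an edge of $P$ by raising its weight one unit at a time until it leaves $P$, there are only $O(m\log m)$ unit steps in total. It remains to spend polylogarithmic time per step.

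\paragraph{Regions are small.}
Cutting $P$ at its edges of level above $j$ yields its \emph{$j$-segments}. The \emph{region} of a $j$-segment consists of the detours that use levels at most $j$ and cost at most $4\cdot2^j$ extra. It has only $O(2^j\log m)$ edges. Otherwise one of its edges would have drawn a much larger bonus, and $P$ would have gone through that edge. A segment can therefore be recomputed in time $\tilde O(2^j)$, and its stored region stays valid for $2^j$ steps.

\paragraph{Gaps are large.}
We must also notice when a $j$-segment should change its edges of level $j$. For this we store its \emph{gap}, the extra cost of the best alternative, and recompute when the gap has been used up. Gaps are typically of order $2^j/\log m$, but we need this \emph{conditioned on the updated edge lying on $P$}, which may be a very unlikely event. We prove it by changing a single bonus in the direction that leaves $P$ unchanged. Level $j$ is then recomputed about once per $2^j/\mathrm{polylog}\,m$ steps. Every level is charged directly to the same steps, so the costs of the levels add up.

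\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic Notation.}
The input $G=(V,E,w)$ may have parallel edges. We fix one topological order and identify vertices with their positions in it. Since $G$ is acyclic, replacing a subpath by another path with the same endpoints always gives a path. We assume that $n\le2m$ and that $m$ exceeds a sufficiently large constant.

\paragraph{Model.}
Arithmetic on reals and drawing a uniform real from an interval take constant time. Amortized time is total time divided by $m$. Until Section~\ref{sec:query}, the deletion sequence is fixed in advance, the weights are arbitrary reals, and $L$ denotes the initial $s$-$t$ distance, which is finite.

\paragraph{Parameters.}
We set
\[
J=\lceil7\log_2m\rceil,\quad B=2m(J+2),\quad T=L+B,\quad \rho=192\ln m,\quad \Nb=2B+m+1 .
\]
Note that $2B\le2^J$ and $\Nb=O(m\log m)$.

\section{Full Algorithm and Analysis}

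We first define the hierarchy and prove its two probabilistic properties, which do not refer to any algorithm. Next we show how to maintain it. Finally, we convert the additive guarantee into stretch $1+\eps$.

\subsection{A Hierarchy of Path Segments}\label{sec:hierarchy}

\begin{definition}[Levels and Bonuses]
Each edge $e$ independently draws a \emph{level} $\lambda(e)\in\{0,\dots,J\}$ with $\Pr[\lambda(e)\ge j]=2^{-j}$ for $0\le j\le J$, and then a \emph{bonus} $b(e)$ uniformly from $[2^{\lambda(e)},2^{\lambda(e)+1})$. Its \emph{length} is $\ell(e)=w(e)-b(e)$. We write $\delta(x,y)$ for the distance with respect to $\ell$, and $b(E)$ for the sum of all bonuses.
\end{definition}

We replace the deletion of an edge $e$ by $2B+2$ \emph{steps}, each adding $1$ to $w(e)$, followed by the removal of $e$. This gives a sequence of at most $m^3$ weighted graphs, called \emph{states}, that does not depend on the bonuses. With probability one, distinct paths have distinct lengths in every state, and we assume this from now on.

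Let $e_\tau$ be the edge of step $\tau$, and let $P_\tau$ be the shortest $s$-$t$ path with respect to $\ell$ just before that step. The step is \emph{active} if $e_\tau\in P_\tau$ and $\ell(P_\tau)\le T$. Let $N$ be the number of active steps.

\begin{fact}\label{fact:steps}
We have $\E[b(E)]\le B/2$ and $N\le B+b(E)+m+1$. In particular, $\E[N]\le\Nb$.
\end{fact}
\begin{proof}
Each level below $J$ contributes at most $1$ to $\E[b(e)]$, and level $J$ contributes at most $2$. This proves the first bound.

The value $\delta(s,t)$ starts at $L-b(E)$ or more and never decreases. If the edge of an active step is on the shortest path after the step, then $\delta(s,t)$ has grown by exactly $1$, from a value of at most $T$. This happens at most $B+b(E)+1$ times. Otherwise the edge has left the shortest path, and none of its later steps is active.
\end{proof}

\begin{definition}[Segments, Regions, and Gaps]\label{def:segments}
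A \emph{$j$-path} is a path whose edges all have level at most $j$. Its \emph{skeleton} is the set of its edges of level exactly $j$. We write $\delta_j(x,y)$ for the minimum length of a $j$-path from $x$ to $y$.
\begin{enumerate}
\item The \emph{$j$-segments} of a path are its maximal nonempty subpaths that are $j$-paths.
\item The \emph{region} $R_j(x,y)$ is the set of edges that lie on some $j$-path from $x$ to $y$ of length at most $\delta_j(x,y)+4\cdot2^j$.
\item Let $\tau$ be an active step with $\lambda(e_\tau)\le j$, and let $Q$ be the $j$-segment of $P_\tau$ containing $e_\tau$. The \emph{gap} $\gamma_{\tau,j}$ is the minimum of $\ell(Q')-\ell(Q)$, just before the step, over all $j$-paths $Q'$ that have the endpoints of $Q$ and a different skeleton. If there is no such $Q'$, or if $\tau$ is any other step, then $\gamma_{\tau,j}=\infty$.
\end{enumerate}
Finally, we let $\Phi_j=\sum_\tau1/(1+\gamma_{\tau,j})$.
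\end{definition}

\begin{theorem}\label{thm:structure}
Let $\good$ be the event that no edge has level $J$ and that, in every state and for all $j,x,y$,
\[
\delta_j(x,y)\le\delta(x,y)+1<\infty\quad\Longrightarrow\quad|R_j(x,y)|\le\rho\,2^j .
\]
Then $\Pr[\good]\ge1-m^{-5}$. Moreover, $\E[\Phi_j]=O(2^{-j}\,\Nb\log^2m)$ for all $0\le j<J$.
\end{theorem}

\paragraph{Bounding the Regions.}
Fix a state and $j,x,y$. If $j>J-4$, then $\rho2^j\ge m$ and there is nothing to prove, so let $j\le J-4$.

Define auxiliary bonuses $b^*$ as follows. If $\lambda(e)\le j$, let $b^*(e)=b(e)$. Otherwise, let $b^*(e)$ be a fresh sample from the bonus distribution conditioned on level at most $j$. Then $b^*\le b$ and $b^*<2\cdot2^j$. The conditional law of $b^*(e)$ is the same in both cases, so $b^*$ is independent of the set of edges of level at least $j+4$.

Let $\delta^*$ be the distance from $x$ to $y$ with respect to $w-b^*$. Let $S$ be the set of edges on paths from $x$ to $y$ whose length with respect to $w-b^*$ is at most $\delta^*+5\cdot2^j$. The set $S$ is determined by $b^*$. Suppose that $\delta_j(x,y)\le\delta(x,y)+1<\infty$. Then
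\[
\delta(x,y)\le\delta^*\le\delta_j(x,y)\le\delta(x,y)+1 ,
\]
and therefore $R_j(x,y)\subseteq S$. If some $f\in S$ had level at least $j+4$, then $b(f)-b^*(f)\ge14\cdot2^j$, and a path through $f$ would give
\[
\delta(x,y)\le\delta^*+5\cdot2^j-14\cdot2^j<\delta^*-1,
\]
a contradiction.

So the implication in the theorem can fail only if $|S|>\rho2^j$ and no edge of $S$ has level at least $j+4$. This has probability at most $(1-2^{-j-4})^{\rho2^j}\le e^{-\rho/16}=m^{-12}$. There are at most $4m^6$ choices for the state and $j,x,y$. An edge of level $J$ exists with probability at most $m2^{-J}\le m^{-6}$. A union bound gives $\Pr[\good]\ge1-m^{-5}$.

\paragraph{Bounding the Gaps.}
The second part of the theorem rests on the following lemma.

\begin{lemma}\label{lem:gap}
For $1\le j<J$ and $0<g\le2^j$, we have $\sum_\tau\Pr[\gamma_{\tau,j}\le g]\le(\rho+7)\,g\,2^{-j}\,\Nb$.
\end{lemma}
\begin{proof}
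Fix a step $\tau$ and write $e=e_\tau$. Whenever the step is active and $\lambda(e)\le j$, let $Q$ be the $j$-segment of $P_\tau$ containing $e$, and let $x,y$ be its endpoints. If $\gamma_{\tau,j}\le g$, then some $j$-path $Q'$ from $x$ to $y$ has $\ell(Q')\le\ell(Q)+g$ and a different skeleton. So one of the following events occurs for some edge $f$. Both include that the step is active and that $\lambda(e)\le j$.
\begin{itemize}
\item $A_f$: we have $\lambda(f)=j$, $f\notin P_\tau$, and some $j$-path from $x$ to $y$ \emph{through} $f$ has length at most $\ell(Q)+g$.
\item $C_f$: we have $\lambda(f)=j$, $f\in Q$, and some $j$-path from $x$ to $y$ \emph{avoiding} $f$ has length at most $\ell(Q)+g$.
\end{itemize}
Here we used that an edge of $Q'$ that is not in $Q$ is not in $P_\tau$ either, since it lies between $x$ and $y$ in the topological order. We will also use that, for any interval $I$ of length $g$,
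\begin{equation}\label{eq:density}
\Pr[\lambda(f)=j\text{ and }b(f)\in I]\le2^{-j-1}\cdot g\,2^{-j}.
\end{equation}

\emph{Lowering a bonus.} Fix the bonuses of all edges except $f$, and suppose that $A_f$ occurs for some value of $b(f)$. For every such value, $P_\tau$ is the shortest path avoiding $f$. This path does not depend on $b(f)$, and hence neither do $Q$, $x$, and $y$. The best $j$-path from $x$ to $y$ through $f$ has length $\ell(Q)+\sigma-b(f)$, where $\sigma$ does not depend on $b(f)$. Since $Q$ is a shortest path, $A_f$ requires $0\le\sigma-b(f)\le g$. Thus \eqref{eq:density} bounds the conditional probability of $A_f$, and we also learn that $\sigma\le g+2^{j+1}\le3\cdot2^j$.

Now give $f$ any bonus of level below $j$, which happens with probability at least $1/2$. This only lengthens the paths through $f$. So $P_\tau$ and $Q$ are as before and the step is still active. Moreover $f\in R_j(x,y)$, because $\sigma\le3\cdot2^j$. Let $A'_f$ be the event that the step is active, $\lambda(e)\le j$, and $f\in R_j(x,y)$. Averaging over the other bonuses gives
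\[
\Pr[A_f]\le g\,4^{-j}\Pr[A'_f].
\]
As $Q$ is a subpath of a shortest path, we have $\delta_j(x,y)=\delta(x,y)$. So under $\good$, at most $\rho2^j$ of the events $A'_f$ occur. Summing over all $f$ and the at most $m^3$ steps yields
\[
\sum_\tau\sum_f\Pr[A_f]\le g\,4^{-j}\bigl(\rho2^j\,\E[N]+m\cdot m^3\cdot m^{-5}\bigr)\le(\rho+1)\,g\,2^{-j}\,\Nb .
\]

\emph{Raising a bonus.} Again fix the bonuses of all edges except $f$, and suppose that $C_f$ occurs for some value of $b(f)$. For every such value, $P_\tau$ is the shortest path through $f$, which does not depend on $b(f)$. Since $f$ has level $j$, neither do $Q$, $x$, and $y$. The best $j$-path from $x$ to $y$ avoiding $f$ has length $\ell(Q)+\sigma'+b(f)$, where $\sigma'$ does not depend on $b(f)$. The event $C_f$ requires $0\le\sigma'+b(f)\le g$, so \eqref{eq:density} applies again.

Now give $f$ any bonus of level $j+1$, which happens with probability at least $2^{-j-2}$. The path $P_\tau$ stays the same and becomes shorter, so the step is still active. Hence the following event $C'_f$ occurs: the step is active, and $f$ is either $e$ itself or the nearest edge of level above $j$ before or after $e$ on $P_\tau$. Therefore $\Pr[C_f]\le2g\,2^{-j}\Pr[C'_f]$. At most three of the events $C'_f$ occur at once, so
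\[
\sum_\tau\sum_f\Pr[C_f]\le6\,g\,2^{-j}\,\E[N].
\]
Adding the two bounds proves the lemma.
\end{proof}

For $j=0$, we simply have $\Phi_0\le N$. For $1\le j<J$, every $\gamma\ge0$ satisfies
\[
\frac1{1+\gamma}\le2^{-j}+\sum_{i=0}^j2^{1-i}\cdot\mathbf 1[\gamma\le2^i].
\]
Only active steps contribute to $\Phi_j$. Lemma~\ref{lem:gap} thus gives $\E[\Phi_j]\le2^{-j}\,\Nb\,(1+2(j+1)(\rho+7))$, which completes the proof of Theorem~\ref{thm:structure}.

\subsection{An Algorithm for Maintaining the Hierarchy}\label{sec:algo}

In this section we prove the additive version of our result.

\begin{theorem}\label{thm:additive}
Given a DAG with real weights and initial $s$-$t$ distance $L<\infty$, there is an algorithm that, under edge deletions, explicitly maintains an $s$-$t$ path of weight at most $L+2B$ until it stops. It stops only if the distance exceeds $L+B$. For every fixed deletion sequence, its expected total time is $O(m\log^7m)$.
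\end{theorem}

\paragraph{Nodes.}
The algorithm redraws the bonuses until $b(E)\le B$. By Fact~\ref{fact:steps} and Markov's inequality, each attempt succeeds with probability at least $1/2$. It stores the shortest $s$-$t$ path $P$ with respect to $\ell$ as a linked list.

For every $j$ and every $j$-segment of $P$ there is a \emph{node} $\nu$ of level $j$. We write $Q(\nu)$ for its segment. The children of $\nu$ are the nodes of the $(j-1)$-segments of $Q(\nu)$, and the root has level $J$ and segment $P$. Every edge of $P$ points to the lowest node containing it. The endpoints $x,y$ of a node never change, but its path may. A node stores
\begin{itemize}
\item $\len(\nu)$, the current length of $Q(\nu)$;
\item $\birth(\nu)$ and $\reg(\nu)$, the values of $\delta_j(x,y)$ and $R_j(x,y)$ at the time of its creation; and
\item a number $\alt(\nu)$, possibly $\infty$.
\end{itemize}
Between steps, every node satisfies the following invariants.
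\begin{enumerate}
\item[(I1)] $Q(\nu)$ is the shortest $j$-path from $x$ to $y$.
\item[(I2)] $\len(\nu)\le\birth(\nu)+2^j$.
\item[(I3)] Every path from $x$ to $y$ inside $\reg(\nu)$ whose skeleton differs from that of $Q(\nu)$ has length at least $\alt(\nu)$.
\end{enumerate}

\begin{claim}\label{clm:contain}
If $\delta_j(x,y)\le\birth(\nu)+2^j+1$, then $\reg(\nu)$ contains every $j$-path from $x$ to $y$ of length at most $\delta_j(x,y)+2^{j+1}$.
\end{claim}
\begin{proof}
Lengths never decrease. So when $\nu$ was created, such a path had length at most $\birth(\nu)+2^j+1+2^{j+1}\le\birth(\nu)+4\cdot2^j$.
\end{proof}

We use two primitives. They consist of sweeps in topological order, and we give the details in Appendix~\ref{app:primitives}.

\begin{lemma}\label{lem:primitives}
Let $\nu$ be a node of level $j$.
\begin{enumerate}
\item A \emph{scan} of $\nu$ takes time $O(|\reg(\nu)|)$. It finds the shortest path $Q'$ from $x$ to $y$ inside $\reg(\nu)$. It also sets $\alt(\nu)$ to the minimum length of a path from $x$ to $y$ inside $\reg(\nu)$ whose skeleton differs from that of $Q'$.
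\item Suppose that $\nu$ satisfies (I1) and $\len(\nu)\le\birth(\nu)+2^j+1$. Then we can \emph{build} fresh nodes for any set of $(j-1)$-segments of $Q(\nu)$, together with all their descendants, in time $O(J\,|\reg(\nu)|)$. The new nodes have been scanned once and satisfy (I1)--(I3). Their regions have total size at most $J\,|\reg(\nu)|$.
\end{enumerate}
\end{lemma}

\paragraph{Handling a Deletion.}
Initially, we compute $P$ and $R_J(s,t)$ from the whole graph, scan the root, and build its descendants. Deletions are handled by Algorithm~\ref{alg:delete}.

\begin{algorithm}[h]
\DontPrintSemicolon
\While{$e\in P$}{
  Let $\nu_{\lambda(e)},\dots,\nu_J$ be the nodes containing $e$, indexed by level.\;
  $w(e)\gets w(e)+1$.\;
  \For{$j=\lambda(e),\dots,J$}{
    Update $\len(\nu_j)$: add $1$ if $j=\lambda(e)$, and otherwise the change of $\len(\nu_{j-1})$.\label{ln:update}\;
    \If{$\len(\nu_j)\ge\alt(\nu_j)$}{
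      Scan $\nu_j$, obtaining the path $Q'$.\;
      \If{the skeletons of $Q'$ and $Q(\nu_j)$ differ}{
        Replace $Q(\nu_j)$ by $Q'$ and set $\len(\nu_j)\gets\ell(Q')$.\;
        Discard the descendants of $\nu_j$ and build new ones.\;
      }
    }
    \If{$j>\lambda(e)$, $\nu_{j-1}$ was not discarded, and $\len(\nu_{j-1})>\birth(\nu_{j-1})+2^{j-1}$}{
      \emph{Renew} $\nu_{j-1}$: discard it with its descendants and build them afresh.\label{ln:renew}\;
    }
  }
  \lIf{$\len(\nu_J)>T$}{stop.}
}
Mark $e$ as removed.\;
\caption{$\textsc{Delete}(e)$}\label{alg:delete}
\end{algorithm}

\begin{claim}\label{clm:correct}
The invariants hold until the algorithm stops. The iterations of the while-loop are exactly the active steps, and each of them increases $\len(\nu)$ by at most $1$ for every node $\nu$ that survives it.
\end{claim}
\begin{proof}
Raising or removing an edge preserves the invariants of every node that does not contain the edge. For the nodes containing $e$, we show by induction on $j$ that, after iteration $j$ of the for-loop, $\nu_j$ satisfies (I1) and (I3) and $\len(\nu_j)$ has grown by at most $1$.

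After Line~\ref{ln:update}, all children of $\nu_j$ satisfy (I1). Hence $Q(\nu_j)$ is the shortest $j$-path between its endpoints among those with its skeleton. Its length has grown by at most $1$, so $\len(\nu_j)\le\birth(\nu_j)+2^j+1$. By Claim~\ref{clm:contain}, the shortest $j$-path lies in $\reg(\nu_j)$. If $\len(\nu_j)<\alt(\nu_j)$, then by (I3) this path is $Q(\nu_j)$. Otherwise the scan finds it, and it equals $Q(\nu_j)$ unless the skeletons differ. In either case (I1) and (I3) hold afterwards, and the hypothesis of Lemma~\ref{lem:primitives} is met whenever we build.

Line~\ref{ln:renew} restores (I2) below the root. The root has $\birth\ge L-B$, and $\len\le L+B$ as long as the algorithm runs. So it satisfies (I2) because $2B\le2^J$.

By (I1) for the root, $P$ is always the shortest $s$-$t$ path. After $2B+2$ steps on $e$, every $s$-$t$ path through $e$ has length more than $T$. So by then $e$ has left $P$ or the algorithm has stopped. Once $e$ has left $P$, its remaining steps are inactive and may be skipped. After the algorithm stops, no step is active.
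\end{proof}

Between deletions we have $w(P)\le\ell(P)+b(E)\le L+2B$. When the algorithm stops, every $s$-$t$ path has weight at least its length, which exceeds $L+B$. This proves the correctness part of Theorem~\ref{thm:additive}.

\paragraph{Bounding the Work.}
We first check that Theorem~\ref{thm:structure} applies to all stored regions.

\begin{claim}\label{clm:size}
Under $\good$, every node of level $j$ has $|\reg(\nu)|\le\rho2^j$.
\end{claim}
\begin{proof}
The paths of the initial nodes are shortest paths, so the claim holds for them. Any other node is created during a step, from some $\nu_i$ with endpoints $x,y$. Before the step, $Q(\nu_i)$ was a subpath of $P$ and so had length $\delta(x,y)$. Therefore it now has length at most $\delta(x,y)+1$. The path of the new node is a subpath of $Q(\nu_i)$, say from $x'$ to $y'$. It has length at most $\delta(x',y')+1$, since otherwise we could shorten $Q(\nu_i)$ by more than $1$. Thus $\delta_j(x',y')\le\delta(x',y')+1$, and $\good$ gives the bound.
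\end{proof}

Next we count the scans. A stored value $\alt(\nu)$ can be out of date, because the alternative path may have been damaged in the meantime. A scan can therefore be triggered although the true gap is large. We show that this costs only a logarithmic factor.

Fix a node $\nu$ of level $j$ and number its scans $0,1,2,\dots$, where scan $0$ is the one at its creation. Let $g_k=\alt(\nu)-\len(\nu)\ge0$ be the value after scan $k$ and the resulting path replacement, if there is one. Call scan $k\ge1$ \emph{widening} if it keeps the skeleton and $1+g_k>2(1+g_{k-1})$. Call it \emph{paid} otherwise.

\begin{lemma}\label{lem:scans}
A node has at most $J+2$ consecutive widening scans. The nodes of level $j$ have at most $5\Phi_j$ paid scans in total.
\end{lemma}
\begin{proof}
We always have $\birth(\nu)\le\len(\nu)\le\birth(\nu)+2^j+1$. So scan $k$ can take place only if $g_{k-1}\le2^j+1$. If it ends a run of $r$ widening scans, then $2^{r-1}\le1+g_{k-1}<2^{j+2}$, and hence $r\le j+2$.

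Now let scan $k$ be paid. Let $I$ be the set of steps in which $\nu_j=\nu$, taken after scan $k-1$ and up to and including the step that triggers scan $k$. At the start of each $\tau\in I$, the path $Q(\nu)$ is the segment $Q$ from Definition~\ref{def:segments}. The sets $I$ of different scans at level $j$ are disjoint. So it suffices to prove
\[
\sum_{\tau\in I}\frac1{1+\gamma_{\tau,j}}\ge\frac15 .
\]

Suppose first that the scan changes the skeleton. The new path has length at most $1$ more than the length of $Q(\nu)$ before the step, and it was no longer before the step than it is now. So the last step of $I$ has $\gamma_{\tau,j}\le1$ and contributes at least $1/2$.

Suppose now that the scan keeps the skeleton and $1+g_k\le2(1+g_{k-1})$. Each step raises $\len(\nu)$ by at most $1$, so $|I|\ge\max\{1,g_{k-1}\}$, and therefore $1+g_k\le4|I|$. Consider the path that attains $\alt(\nu)$ after scan $k$. Its skeleton differs from that of $Q(\nu)$ throughout $I$, and its length at the start of any $\tau\in I$ was at most its present length. At that time, $\len(\nu)$ was at least its present value minus $|I|$. Hence $1+\gamma_{\tau,j}\le1+g_k+|I|\le5|I|$ for every $\tau\in I$, and the sum is at least $1/5$.
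\end{proof}

\paragraph{Putting It All Together.}
Assume $\good$. A widening scan builds nothing. So a maximal run of widening scans of $\nu$ costs $O(J\,|\reg(\nu)|)$, and we charge this to the paid scan preceding the run or, if there is none, to the creation of $\nu$. We also charge the discarding of a node to its creation. By Lemma~\ref{lem:primitives} and Claim~\ref{clm:size}, the costs including these charges are:
\begin{itemize}
\item $O(J^2m)$ for the initialization;
\item $O(J^2\rho2^j)$ for each paid scan at level $j$, and for each renewal of a node of level $j-1$;
\item $O(J)$ for the rest of each active step, and $O(1)$ for the rest of each deletion.
\end{itemize}
There are at most $5\Phi_j$ paid scans at level $j$. There are none at level $J$, since no edge has level $J$ and so $\alt=\infty$ at the root. A node of level $j-1$ is renewed only after taking part in more than $2^{j-1}$ steps, and each step involves at most one node per level. So level $j-1$ has at most $N/2^{j-1}$ renewals. The total time is therefore
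\[
O\Bigl(J^2m+J^3\rho N+J^2\rho\sum_{j<J}2^j\Phi_j\Bigr).
\]

By Fact~\ref{fact:steps} and Theorem~\ref{thm:structure}, the expectation of this expression over unconditioned bonuses is $O(\Nb\log^6m)=O(m\log^7m)$. If $\good$ fails and $b(E)\le B$, there are at most $\Nb$ active steps, each taking time $O(J^2m)$. This contributes $O(m^{-5}\cdot\Nb J^2m)=O(1)$ to the expectation. Conditioning on $b(E)\le B$ at most doubles the expected time. This completes the proof of Theorem~\ref{thm:additive}.

\subsection{Answering Distance Queries}\label{sec:query}

We now prove Theorem~\ref{thm:main}. The algorithm works in phases. At the start of a phase, it computes $D=\dist_G(s,t)$ exactly in time $O(m)$. If $D=\infty$, it reports this and is finished. Otherwise it sets $\widetilde d=(1+\eps)D$ and $c=\eps D/(2B)$. It then runs the algorithm of Theorem~\ref{thm:additive}, with fresh randomness, on the current graph with weights $w/c$. When that algorithm stops, the pending deletion is carried out and a new phase begins.

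\paragraph{Stretch Analysis.}
During a phase, the maintained path has weight at most $D+2Bc=(1+\eps)D$. Since distances do not decrease,
\[
\dist_G(s,t)\le w(P)\le\widetilde d\le(1+\eps)\cdot\dist_G(s,t).
\]

\paragraph{Runtime Analysis.}
A phase ends only when the distance exceeds $D+Bc=(1+\eps/2)D$. Finite distances lie in $[1,nW]$, so there are $O(\eps^{-1}\log(nW))$ phases.

Consider an adversary that sees $\widetilde d$. Condition on its own random choices and on everything that happened before the current phase. The estimate is constant during the phase. Hence the deletions of the phase form a prefix of one fixed sequence, namely the one the adversary would produce if the estimate never changed again. By Theorem~\ref{thm:additive}, the phase takes expected time $O(m\log^7m)$. Summing over the phases proves Theorem~\ref{thm:main}.

\paragraph{Longest Paths.}
For Corollary~\ref{cor:longest}, let $D$ be the weight of a longest $s$-$t$ path at the start of the phase, report $(1-\eps)D$, and use the weights $-w/c$ with the same $c$. The maintained path has weight at least $(1-\eps)D$. The phase ends only when every $s$-$t$ path has weight less than $(1-\eps/2)D$. The number of phases and the time per phase are as before.

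\begin{thebibliography}{99}\small
\bibitem{BV06} R.~Beier and B.~V\"ocking. Typical properties of winners and losers in discrete optimization. \emph{SIAM J. Comput.}, 2006.
\bibitem{Ber16} A.~Bernstein. Maintaining shortest paths under deletions in weighted directed graphs. \emph{SIAM J. Comput.}, 2016.
\bibitem{BPW19} A.~Bernstein, M.~Probst, and C.~Wulff-Nilsen. Decremental strongly-connected components and single-source reachability in near-linear time. \emph{STOC}, 2019.
\bibitem{BGS21} A.~Bernstein, M.~Probst Gutenberg, and T.~Saranurak. Deterministic decremental SSSP and approximate min-cost flow in almost-linear time. \emph{FOCS}, 2021.
\bibitem{BPW20} A.~Bernstein, M.~Probst Gutenberg, and C.~Wulff-Nilsen. Near-optimal decremental SSSP in dense weighted digraphs. \emph{FOCS}, 2020.
\bibitem{BCKLMPS24} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P.~Liu, S.~Meierhans, M.~Probst Gutenberg, and S.~Sachdeva. Almost-linear time algorithms for decremental graphs: Min-cost flow from duality. \emph{FOCS}, 2024.
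\bibitem{CKLMP24} L.~Chen, R.~Kyng, Y.~P.~Liu, S.~Meierhans, and M.~Probst Gutenberg. Almost-linear time algorithms for incremental graphs: Cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. \emph{STOC}, 2024.
\bibitem{CLMW26} B.~Cui, H.~Li, X.~Miao, and H.~Wang. Partially dynamic single-source shortest paths in almost-linear time. arXiv:2610.07468, 2026.
\bibitem{ES81} S.~Even and Y.~Shiloach. An on-line edge-deletion problem. \emph{J. ACM}, 1981.
\bibitem{FNP23} S.~Forster, Y.~Nazari, and M.~Probst Gutenberg. Deterministic incremental APSP with polylogarithmic update time and stretch. \emph{STOC}, 2023.
\bibitem{HKN14} M.~Henzinger, S.~Krinninger, and D.~Nanongkai. Sublinear-time decremental algorithms for single-source reachability and shortest paths on directed graphs. \emph{STOC}, 2014.
\bibitem{HKN15} M.~Henzinger, S.~Krinninger, and D.~Nanongkai. Improved algorithms for decremental single-source reachability on directed graphs. \emph{ICALP}, 2015.
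\bibitem{HKN18} M.~Henzinger, S.~Krinninger, and D.~Nanongkai. Decremental single-source shortest paths on undirected graphs in near-linear total update time. \emph{J. ACM}, 2018.
\bibitem{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. \emph{STOC}, 2015.
\bibitem{Ita88} G.~F.~Italiano. Finding paths and deleting edges in directed acyclic graphs. \emph{Inf. Process. Lett.}, 1988.
\bibitem{KV05} A.~Kalai and S.~Vempala. Efficient algorithms for online decision problems. \emph{J. Comput. Syst. Sci.}, 2005.
\bibitem{Kin99} V.~King. Fully dynamic algorithms for maintaining all-pairs shortest paths and transitive closure in digraphs. \emph{FOCS}, 1999.
\bibitem{KMPS26} R.~Kyng, S.~Meierhans, M.~Probst Gutenberg, and A.~Sulser. A simpler and faster min-cost flow solver via min-ratio cycles from distance oracles. arXiv:2609.23852, 2026.
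\bibitem{Liu26} Y.~P.~Liu. Incremental shortest paths in almost-linear time via a modified interior point method. 2026.
\bibitem{MVV87} K.~Mulmuley, U.~V.~Vazirani, and V.~V.~Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica}, 1987.
\bibitem{Pug90} W.~Pugh. Skip lists: A probabilistic alternative to balanced trees. \emph{Commun. ACM}, 1990.
\bibitem{RZ11} L.~Roditty and U.~Zwick. On dynamic shortest paths problems. \emph{Algorithmica}, 2011.
\bibitem{TZ05} M.~Thorup and U.~Zwick. Approximate distance oracles. \emph{J. ACM}, 2005.
\end{thebibliography}

\appendix

\section{Implementing Scans and Builds}\label{app:primitives}

This appendix proves Lemma~\ref{lem:primitives}. Every region is stored as a list of edges sorted by tail, and edges marked as removed are skipped. Given such a list and vertices $x,y$, one forward sweep and one backward sweep compute all distances from $x$ and all distances to $y$ inside the list. This takes linear time for lengths of either sign. For each edge $h$ in the list, we obtain the minimum length $\theta(h)$ of a path from $x$ to $y$ through $h$ inside the list.

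\paragraph{Scans.}
The sweeps over $\reg(\nu)$ give the path $Q'$. Let $f_1,\dots,f_r$ be its skeleton edges in order. Call an edge $h\notin Q'$ \emph{deviating} if $\lambda(h)=j$, or if
\[
\mathrm{tail}(h)\le\mathrm{tail}(f_i)<\mathrm{head}(h)\quad\text{for some }i .
\]
For each $i$, every path from $x$ to $y$ has exactly one edge satisfying these two inequalities. So the path avoids $f_i$ if and only if it contains an edge outside $Q'$ that satisfies them. Consequently, a path has a different skeleton from $Q'$ if and only if it contains a deviating edge.

We set $\alt(\nu)$ to the minimum of $\theta(h)$ over the deviating edges. To test $h$, it suffices to look at the first $f_i$ whose tail is not before the tail of $h$. All tests can therefore be done in one merge of the two sorted lists.

\paragraph{Builds.}
Let $Q''$ be a $(j-1)$-segment of $Q(\nu)$ with endpoints $x',y'$. By (I1), it is the shortest $(j-1)$-path from $x'$ to $y'$. Take any $(j-1)$-path from $x'$ to $y'$ of length at most $\ell(Q'')+4\cdot2^{j-1}$. Substituting it for $Q''$ in $Q(\nu)$ gives a $j$-path of length at most $\delta_j(x,y)+2^{j+1}$, which lies in $\reg(\nu)$ by Claim~\ref{clm:contain}.

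We can thus compute the region of the new node as follows. Take the edges of $\reg(\nu)$ that have level at most $j-1$ and tail in $[x',y')$, and sweep them with respect to $x',y'$. Then $R_{j-1}(x',y')$ consists exactly of the edges $h$ with $\theta(h)\le\ell(Q'')+4\cdot2^{j-1}$. We create the node with this region and with $\birth=\len=\ell(Q'')$, and we scan it. It now satisfies (I1)--(I3), so we can recurse on its own segments.

The intervals $[x',y')$ of different segments at one level are disjoint. So at each of the at most $J$ levels below $\nu$, the new regions are disjoint nonempty subsets of $\reg(\nu)$, and they are computed and scanned in total time $O(|\reg(\nu)|)$. The pointers from the edges of the path to their lowest nodes are set along the way. \qed

\end{document}
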